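\documentclass[11pt,oneside]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\eps}{\varepsilon}

\title{Large surgeries on links bound no small 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Y$ be a sufficiently large integral surgery on any $n$-component link. We show that a smooth filling of $Y$ with trivial mod 2 first homology has second Betti number at least of order $\log n$. The filling need not be definite or spin. It follows that Seifert fibered homology spheres have unbounded surgery number, even up to homology cobordism, and that two-bridge knots have unbounded nonorientable four-genus. Our argument uses $SU(3)$-connections of small energy, in families parametrized by the loop group.
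\end{abstract}

\section{Introduction}

By the theorem of Lickorish and Wallace \cite{Lic,Wall}, a closed oriented 3-manifold $Y$ can always be presented by integral surgery on a link in $S^3$. The fewest components in such a link is the \emph{surgery number} of $Y$ \cite{Auck}; allowing rational coefficients gives the \emph{Dehn surgery number}. The trace of a framed link with $b$ components is a simply connected 4-manifold with $b_2=b$, so one can hope to bound the surgery number by ruling out small fillings of $Y$. The trouble is that a hypothetical trace need be neither definite nor spin.

For a long time the best lower bound for manifolds with cyclic first homology was two. It was reached by Boyer and Lines in 1990 with the Casson invariant \cite{BL}, by Auckly in 1997 with gauge theory \cite{Auck}, and for Seifert fibered homology spheres by Hom, Karakurt and Lidman in 2016 with Heegaard Floer homology \cite{HKL}. In 2024 Liu and Piccirillo \cite{LP} reached it with the $10/8$-theorem, in a situation where the trace is forced to be spin. In 2026 Daemi, Liu and Miller Eismeier \cite{DLM} proved that the Dehn surgery number of homology spheres is unbounded. They use Fr\o yshov's invariant $q_3$ \cite{Fro}, which bounds $b^+$ or $b^-$ of a filling according to its sign. As they observe, no invariant of this kind can help with Seifert fibered spaces, each of which has a trace with $b^+\le1$ and a trace with $b^-\le 1$. For lens spaces, Aceto, McCoy and Park \cite{AMP} gave unbounded lower bounds for definite fillings, and Golla and Kegel \cite{GK} recently found the first examples with surgery number three.

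Here we give an obstruction which sees the whole second Betti number of a filling, and which applies to large surgeries on every link. Throughout, $\F=\Z/2$, and 4-manifolds are smooth, compact, connected and oriented.

\begin{theorem}\label{thm:main}
For every $n$-component link $L\subset S^3$ there is an integer $p_0$ with the following property. If $p_1,\dots,p_n\ge p_0$ are integers and $S^3_{p_1,\dots,p_n}(L)$ bounds a 4-manifold $X$ with $H_1(X;\F)=0$, then
\[
n\le 13^{\,8(b^-(X)+1)}\,\bigl(b_2(X)+1\bigr).
\]
In particular, $b_2(X)\ge\frac1{24}\ln n-1$.
\end{theorem}

The same lower bound therefore holds for the surgery number. Applied to unlinks, the theorem gives the following.

\begin{corollary}\label{cor:seifert}
For every $b$ there are Seifert fibered integer homology spheres which bound no 4-manifold $X$ with $H_1(X;\F)=0$ and $b_2(X)\le b$. They are not $\F$-homology cobordant to any 3-manifold of surgery number at most $b$.
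\end{corollary}

Because $X$ may have fundamental group and odd torsion, the theorem also applies to branched double covers of the 4-ball. Let $\gamma_4(J)$ be the least first Betti number of a smooth connected nonorientable surface in $B^4$ bounded by the knot $J$. Batson \cite{Bat} proved that $\gamma_4$ is unbounded on torus knots. His bound and that of \cite{OSS} give nothing for alternating knots, and the bounds of Gilmer and Livingston for sums of two-bridge knots \cite[Section 8]{GL} require the surface to be ribbon. To our knowledge it was not known whether $\gamma_4$ is bounded on alternating knots.

\begin{corollary}\label{cor:knots}
Let $n$ be even, and let $p_1,\dots,p_n$ be sufficiently large even integers. The two-bridge knot $J$ with continued fraction $[p_1,\dots,p_n]^-$ has $\gamma_4(J)\ge\frac1{24}\ln n-1$.
\end{corollary}

The branched double covers of these knots are lens spaces of large surgery number, as asked about in \cite{GK}. They also mark two limits of Theorem \ref{thm:main}. It is a smooth statement, since lens spaces bound simply connected topological 4-manifolds with $b_2\le2$ \cite{Edm}. It does not bound the rational Dehn surgery number, which is one for a lens space. We have no reason to think that the logarithm is sharp.

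As in \cite{LP}, we glue the hypothetical filling to a known one and apply gauge theory to the closed manifold. A large framing lets us prescribe the restriction of a connection to the corresponding 2-sphere at almost no cost in energy. We then show by homotopy theory that a small $X$ has too few bundles to accommodate all of these prescriptions.

Several ingredients have precedents. Small energy is used to exclude bubbling in Furuta's work on homology cobordism \cite{Fur}, and our equations are a kind of holonomy perturbation \cite{Flo}. The use of the mod 2 Euler class of the obstruction bundle at the trivial connection goes back to Donaldson \cite{Don}, and underlies \cite{Fro,DLM}. Strle \cite{Str} constrained configurations of surfaces of positive square when there are $b^+$ of them. The last step of our proof is a form of the ghost lemma \cite{Chr}.

\section{Preliminaries}

Homology and cohomology have coefficients in $\F$ unless we say otherwise. Let $G=SU(3)$, with Lie algebra $\g$, an invariant inner product, and the associated bi-invariant metric. Let $V\cong(\Z/2)^3$ be the group of automorphisms of $G$ generated by complex conjugation and by conjugation by diagonal matrices with entries $\pm1$. The fixed subgroup $G^V$ is $(\Z/2)^2$.

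The representation $\g$ contains all seven nontrivial real characters of $V$, and does not contain the trivial one. Its Euler class
\[
e\in H^8(BV)
\]
is therefore a nonzero element of a polynomial ring. Also, each proper subgroup of $V$ fixes a nonzero vector of $\g$.

\subsection{Some spaces of bundles}

For a based complex $R$, let $\Bun(R)$ be the space of based maps from $R$ to the 2-localization $BG_{(2)}$. We use functorial models, so that $V$ acts on $\Bun(R)$. A $\Z_{(2)}$-homology equivalence of complexes induces a weak equivalence on $\Bun$. Put
\[
\Omega=\Bun(S^2),\qquad K=\Bun(S^3).
\]
These are the 2-localizations of $\Omega G$ and $\Omega^2G$, and clutching gives a $V$-map $\Omega G\to\Omega$. When equivariance plays no role, we replace $K$ by a weakly equivalent topological group.

Let $\iota_1,\dots,\iota_N$ generate $\pi_2(\bigvee_NS^2)$, and let $\eta$ be the Hopf map. An element of $\pi_3(\bigvee_NS^2)$ can be written uniquely as
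\[
\alpha=\sum_a\alpha_{aa}\,\iota_a\circ\eta+\sum_{a<c}\alpha_{ac}\,[\iota_a,\iota_c].
\]
We identify $\alpha$ with the symmetric integer matrix $(\alpha_{ac})$. Maps between wedges of 2-spheres act on these matrices by congruence. Precomposition with $\alpha$ is a $V$-map $\alpha^*\colon\Omega^{\times N}\to K$.

We need three classical computations.
\begin{enumerate}
\item[(a)] The standard inclusion $\Sigma\CP^2\subset G$ has an adjoint $\CP^2\to\Omega G$. The Pontryagin ring $H_*(\Omega G)$ is polynomial on the images of the generators of $H_2(\CP^2)$ and $H_4(\CP^2)$ \cite{Bott}. The bundle on $\CP^2\times S^2$ so defined has mod 2 Chern classes $c_2=x\times[S^2]^*$ and $c_3=x^2\times[S^2]^*$, where $x$ generates $H^2(\CP^2)$.
\item[(b)] $\pi_2(K)=0$, $\pi_4(K)=\Z/2$ and $\pi_6(K)=\Z/4$ \cite{MT}.
\item[(c)] The ring $H_*(K)$ has a filtration whose associated graded ring is
\[
\Lambda[x_1,x_3,x_7,\dots]\otimes\F[y_6,y_{14},y_{30},\dots],
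\]
where the subscripts $2^i-1$ and $2^i-2$ are degrees; see \cite{Rav}.
\end{enumerate}
Statement (c) can be recovered from (a). Dualizing (a) gives $H^*(\Omega G)=\bigotimes_{i\ge1}\F[u_{2^i}]/(u_{2^i}^4)$, so the ring displayed in (c) is the $E^2$-term of the Eilenberg--Moore spectral sequence of Hopf algebras converging to $H_*(K)$. A first nonzero differential would carry a generator to a decomposable primitive. Such a primitive is a square and has degree divisible by four, which the degrees of the generators do not allow.

Let $\widetilde K$ be the universal cover of $K$, so that $K\simeq S^1_{(2)}\times\widetilde K$. By (b) and (c), $\widetilde K$ is 2-connected,
\begin{equation}\label{eq:lowdegrees}
H_4(\widetilde K)=H_8(\widetilde K)=0,\qquad H_6(\widetilde K)=H_6(K)=\F\cdot t,
\end{equation}
and \emph{all Pontryagin powers of the class $t$ are nonzero}.

\begin{lemma}\label{lem:pairing}
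Let $C=S^2\times\CP^2$, and map $C$ to $\Omega\times\Omega$ using $S^2\subset\CP^2\to\Omega G$.
\begin{enumerate}
\item If $\alpha\in\pi_3(S^2\vee S^2)$ has $\alpha_{12}$ odd, then the composite $C\to\Omega\times\Omega\xrightarrow{\alpha^*}K$ takes $[C]$ to $t$.
\item For every $\alpha\in\pi_3(\bigvee_NS^2)$, the map $\alpha^*\colon\Omega^{\times N}\to K$ is zero on homology in degrees greater than $18N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove (1) for $\alpha=[\iota_1,\iota_2]$, the attaching map of the top cell of $S^2\times S^2$. Let $\Pi$ be the homotopy fiber of
\[
\Sq^4j_6+j_4j_6\colon K(\F,4)\times K(\F,6)\longrightarrow K(\F,10),
\]
where $j_4$ and $j_6$ are the fundamental classes. Since $\Sq^4c_3=c_2c_3$, the classes $(c_2,c_3)$ lift to a map $BG_{(2)}\to\Pi$. After looping three times, the defining map of $\Pi$ becomes $\Sq^4$ of a class of degree three, which is zero. So the inclusion of the fiber $K(\F,6)\to\Omega^3\Pi$ has a retraction, and is injective on homology.

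Let $x,x'$ be the degree two generators of $H^*(C)$, and let $a,a'$ be those of $H^*(S^2\times S^2)$. Our bundle over $C\times(S^2\vee S^2)$ has $c_2=xa+x'a'$ and $c_3=x'^2a'$. These classes extend over $C\times S^2\times S^2$, where
\[
\Sq^4c_3+c_2c_3=xx'^2aa'.
\]
The extension lifts the composite $C\to K\to\Omega^3\Pi$ to $K(\F,6)$. The class of the lift is the obstruction $xx'^2$ just computed. Hence $[C]$ has nonzero image in $H_6(K)$, and this image is $t$.

For a map $f\colon(\CP^2)^I\to K$, regard $f_*$ as an element of the commutative ring $H^*((\CP^2)^I)\otimes H_*(K)$. Pointwise multiplication of maps corresponds to multiplication in this ring. Let $x_i$, for $i\in I$, be the degree two generators. By \eqref{eq:lowdegrees}, the restriction of $\eta^*$ to $\CP^2$ gives the element $1$. By \eqref{eq:lowdegrees}, the previous paragraph, and the symmetry of the Whitehead product, the restriction of $[\iota_1,\iota_2]^*$ to $\CP^2\times\CP^2$ gives
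\[
1+(x_1x_2^2+x_1^2x_2)t=(1+x_1x_2^2t)(1+x_2x_1^2t).
\]

Now give each $i\in I$ a type $a(i)\in\{1,\dots,N\}$, and map $(\CP^2)^I\to\Omega^{\times N}$ by multiplying together the factors of each type. Expanding $\alpha$ under the corresponding pinch map shows that the composite with $\alpha^*$ gives
\begin{equation}\label{eq:product}
\prod_{i\ne j}\bigl(1+x_ix_j^2\,t\bigr)^{\alpha_{a(i)a(j)}}.
\end{equation}
Each factor has square $1$, so only the parities of the exponents matter. This proves (1) in general.

By (a), these maps from products of copies of $\CP^2$ account for all of $H_*(\Omega^{\times N})$. For (2) it therefore suffices to show that $t^m$ has coefficient zero in \eqref{eq:product} when $m>3N$. The coefficient is a sum over sets of $m$ arrows $i\to j$ with odd exponent, where an arrow contributes $x_ix_j^2$. Since $x_j^3=0$, a set can contribute only if its heads are distinct, no head is a tail, and each tail is used at most twice.

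Fix the set of heads and the multiset of tails; this fixes the monomial. Some type occurs $h\ge4$ times among the heads, and permuting those heads acts on the corresponding sets of arrows. Each stabilizer has order $2^r$ with $r\le h/2$. Since $h\geq4$, the orbit size $h!/2^r$ is even, and the sum vanishes.
\end{proof}

\subsection{Some vanishing restriction maps}

Given a fibration $E\to B$ over a CW complex, write $h^*(B)$ for the cohomology of $B$ with coefficients in the parametrized spectrum whose fibers are $H\F\wedge(E_x)_+$. In other words, $h^*(B)$ is the cohomology of $B$ with coefficients in the chains of the fibers. We use the following standard properties; see \cite[Chapters 19 and 20]{MS}.
\begin{enumerate}
\item[(h1)] The groups $h^*$ are contravariant under pullback and homotopy invariant. The map $E\to B$ induces a natural augmentation $h^i(B)\to H^i(B)$.
\item[(h2)] If $B$ is a compact manifold, then $h^i(B)\cong H_{\dim B-i}(E,E|_{\partial B})$. Under this isomorphism, the augmentation is projection to $B$ followed by Poincar\'e duality. If $B'$ is a closed manifold, restriction from $B\times B'$ to $B\times\{\mathrm{pt}\}$ is the Gysin map given by intersecting with the fiber over that point.
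\item[(h3)] If $V$ acts on the fibration, freely on $B$, then $h^*(B/V)$ is filtered by the skeleta of $BV$. The associated natural spectral sequence has $E_2^{s,i}=H^s(V;h^i(B))$.
\end{enumerate}

For the next lemma, fix an integer $b\ge0$ and a fibration $w\colon W\to K$ which is zero on homology in degrees greater than $36b$. A space mapping to $K$ is given the pullback of $W$.

\begin{lemma}\label{lem:ghost}
Let $\varphi\colon C\to K$ be a based map with $\varphi_*[C]=t$, and let $f\colon B\to K$ be a map from a finite complex of dimension at most $\delta$. There is a positive integer $T\le2(\delta+12b+1)$ with the following property. If $B\times C^T$ is mapped to $K$ by
\[
(x,z_1,\dots,z_T)\longmapsto f(x)\varphi(z_1)\cdots\varphi(z_T),
\]
then the restriction $h^i(B\times C^T)\to h^i(B)$ is zero for all $i\ge0$.
\end{lemma}

\begin{proof}
Let $m$ be the least power of two with $6m\ge2\delta+36b+3$, and let $T=2m-1$. Then $T\le 2(\delta+12b+1)$. Replace $B$ by a regular neighborhood in $\mathbb R^{2\delta+1}$, and put
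\[
\mathcal E=\{(x,g,v)\in B\times K\times W: f(x)g=w(v)\}.
\]
We write $\partial\mathcal E$ for the part with $x\in\partial B$. Projection to $g$ makes $(\mathcal E,\partial\mathcal E)$ a pair of fibrations over $K$. Let $(E_0,\partial E_0)$ be its fiber over $1$, and let $(E,\partial E)$ be its pullback to $C^T$. Thus $E_0$ and $E$ are the pullbacks of $W$ to $B$ and $B\times C^T$. By (h2) and duality of vector spaces, it suffices to show that the Gysin map
\[
\iota_!\colon H^j(E_0,\partial E_0)\longrightarrow H^{j+6T}(E,\partial E)
\]
vanishes for $j\le2\delta+1$. Fix a class $\beta$ of such a degree $j$, and note that $j\le6m-2$.

Let $\xi_i\in H^6(C^T)$ be the top class of the $i$th factor, and let $\sigma_r$ be the $r$th elementary symmetric function of the $\xi_i$. Since $\xi_i^2=0$, we have $\sigma_r\sigma_s=\binom{r+s}{r}\sigma_{r+s}$. Since $m$ is a power of two,
\begin{equation}\label{eq:lucas}
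\sigma_{m-1}\sigma_r=0\quad(0<r<m),\qquad\sigma_{m-1}\sigma_m=\sigma_T.
\end{equation}

We claim first that $\sigma_m$ pulls back to zero on $E$. Choose $\zeta\in H^{6m}(K)$ with $\langle\zeta,t^m\rangle=1$. The image of $\varphi_*$ is spanned by $1$ and $t$, so $\zeta$ pulls back to $\sigma_m$ on $C^T$. On the other hand, $\mathcal E\cong B\times W$, and its projection to $K$ is $(x,v)\mapsto f(x)^{-1}w(v)$. This map is zero on homology in degree $6m>\delta+36b$. So $\zeta$ pulls back to zero on $\mathcal E$, which proves the claim.

We claim next that $\sigma_{m-1}\otimes\beta$ is a permanent cycle in the Serre spectral sequence of $(E,\partial E)\to C^T$. This will finish the proof. Indeed, let $\widehat\beta\in H^*(E,\partial E)$ have this leading term. By \eqref{eq:lucas}, the product $\sigma_m\widehat\beta$ lies in the top filtration and has leading term $\sigma_T\otimes\beta$. So $\iota_!\beta=\sigma_m\widehat\beta$, and this is zero by the first claim.

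To prove the second claim, let $\mathcal C$ be the normalized chain complex on the singular simplices of $K$ whose 2-dimensional faces are constant at $1$. It is a differential graded Hopf algebra which computes $H_*(\widetilde K)$ and vanishes in degrees one and two. Brown's theorem \cite{Bro} provides a twisting cochain $\tau$ on $\mathcal C$, with values in the endomorphisms of $C_*(E_0,\partial E_0)$. The resulting twisted tensor products compute the homology and the Serre spectral sequences of the pullbacks of $(\mathcal E,\partial\mathcal E)$. Any coalgebra mapping to $\mathcal C$ has such a twisted tensor product. A quasi-isomorphism of simply connected coalgebras over $\mathcal C$ induces an isomorphism of spectral sequences from $E_2$ on.

Up to homotopy, $\varphi$ factors through the quotient $C'$ of $C$ by its 2-skeleton. This quotient has two 4-cells and one 6-cell. Represent their homology classes by cycles $s_1,s_2,\bar t$ made of singular simplices with constant 3-dimensional faces. These cycles are primitive for degree reasons. By \eqref{eq:lowdegrees}, the image of $s_i$ in $\mathcal C$ is the boundary of a chain $u_i\in\mathcal C_5$, which is also primitive for degree reasons. We obtain coalgebras over $\mathcal C$
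\[
D=\langle1,\bar t\rangle\ \subset\ D''=\langle1,s_1,s_2,u_1,u_2,\bar t\rangle\ \supset\ D'=\langle1,s_1,s_2,\bar t\rangle,
\]
and the first inclusion is a quasi-isomorphism. Their $T$th tensor powers map to $\mathcal C$ by the Pontryagin product. The Eilenberg--Zilber map, which is a map of coalgebras, makes $(D')^{\otimes T}$ a model for the chains on $(C')^T$.

It is therefore enough to prove the claim over $D^{\otimes T}$. We can then transport it to $(D'')^{\otimes T}$, restrict to $(D')^{\otimes T}$, and pull back to $C^T$. Over $D^{\otimes T}$ the twisted cochain complex is
\[
\F[\xi_1,\dots,\xi_T]/(\xi_i^2)\otimes C^*(E_0,\partial E_0),\qquad
d(a\otimes\beta)=a\otimes d\beta+\sum_{r\ge1}a\sigma_r\otimes\tau(\bar t^{\,r})^*\beta,
\]
where $\tau(\bar t^{\,r})^*$ lowers degree by $6r-1$. Take $a=\sigma_{m-1}$, and represent $\beta$ by a cocycle. The terms with $r<m$ vanish by \eqref{eq:lucas}. The terms with $r\ge m$ vanish because $j\le6m-2$. So $\sigma_{m-1}\otimes\beta$ is a cocycle.
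\end{proof}

\subsection{Some moduli spaces of small energy}

Let $P$ be the trace of the link $L=L_1\cup\dots\cup L_n$ with framings $p_1,\dots,p_n$. The core of the $i$th 2-handle, together with a singular disc for $L_i$ in $B^4$, gives a based map $S_i\colon S^2\to P$. All of the gauge theory we need is contained in the next statement.

\begin{proposition}\label{prop:moduli}
Let $B$ be a closed manifold with a free $V$-action, and let $y=(y_1,\dots,y_n)\colon B\to(\Omega G)^n$ be a smooth $V$-equivariant family of loops. There is a number $p_0$, depending only on $L$ and $y$, with the following property. Suppose that all $p_i\ge p_0$, and that $P$ is embedded, preserving orientation, in a closed 4-manifold $Z$ with $H_1(Z;\F)=0$ and $b^+(Z)=n+k$.

Then there are a closed free $V$-manifold $M$ of dimension $\dim B-8k$ and $V$-maps $\pi\colon M\to B$ and $M\to\Bun(Z)$ such that:
\begin{enumerate}
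\item the composite $M\to\Bun(Z)\xrightarrow{S_i^*}\Omega$ is $V$-homotopic to $y_i\circ\pi$;
\item if $B^0\subset B$ is an invariant open set on which all the loops $y_i$ are constant, then the Poincar\'e dual of $\pi_*[M/V]$ restricts to $e^k$ on $B^0/V$.
\end{enumerate}
\end{proposition}

The proof uses the following form of Uhlenbeck's theorem. Connections are of Sobolev class $L^6_1$, and so are continuous.

\begin{lemma}\label{lem:uhl}
Let $D$ be a compact 4-ball with a Riemannian metric, and let $D'$ be a compact subset of its interior. There are $\eps_0,c_0>0$ such that any connection $A$ with
\[
\eps:=\|F_A\|_{L^2(D)}+\|F_A^+\|_{L^\infty(D)}\le\eps_0
\]
has a gauge in which its connection form satisfies $\|a\|_{C^0(D')}+\|a\|_{L^6_1(D')}\le c_0\eps$. The constants can be chosen uniformly for metrics $C^2$-close to the Euclidean one.
\end{lemma}

\begin{proof}
There is a Coulomb gauge for the Euclidean metric with $\|a\|_{L^2_1}\le c\eps$ \cite{Uhl}. In it, $a$ solves the elliptic system $d^*a=0$, $d^+a=F_A^+-(a\wedge a)^+$. Apply the $L^3$ elliptic estimate to $\chi a$, for a cutoff function $\chi$. The quadratic term is at most $c\|a\|_{L^4}\|\chi a\|_{L^{12}}$ and can be absorbed, since $L^3_1\subset L^{12}$. This bounds $a$ in $L^{12}$ on a smaller ball. The $L^6$ elliptic estimate then gives the result. See also \cite[Section 2.3]{DK}.
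\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moduli}]
We will cut each 2-handle into many cells of bounded geometry and allow a little self-dual curvature in each cell. The main step is an estimate showing that the total amount of curvature is small.

\medskip\noindent\emph{The metric.}
Let $q$ be a positive integer, to be chosen in terms of $L$ alone. Write
\[
p_i=q_{i1}+\dots+q_{i\ell_i},\qquad q\le q_{ij}<2q,\qquad \ell_i=\lfloor p_i/q\rfloor.
\]
Let $\mathbb D$ be the disc of radius two. Let $\rho\ge0$ be a 2-form of integral one supported in the open unit disc.

The $i$th handle is a $\mathbb D$-bundle over its core. It is trivialized along the boundary by the Seifert framing, and has relative Euler number $p_i$. Identify the core with the cylinder $[-1,\ell_i+1]\times\mathbb R/\Z$, capped off at the end $\ell_i+1$. For $1\le j\le\ell_i$ let $Q_{ij}$ be the square $[j-1,j]\times[0,1]$, and call the disc of radius $1/4$ about its center a \emph{twist disc}. Extend the trivialization over the complement of the twist discs, so that the relative Euler number over the twist disc in $Q_{ij}$ is $q_{ij}$.

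Over the cylinder minus the twist discs, use the product metric and put $\psi=\rho$. Over each twist disc, extend the metric, and extend $\psi$ as a closed form supported in the unit disc bundle, using a model which depends only on $q_{ij}$. If $N_{ij}$ is the part of the handle over $Q_{ij}$, then
\[
\int_{N_{ij}}\psi\wedge\psi=q_{ij}.
\]
On $B^4$ and over the caps, fix metrics which depend only on $L$. Extend the metric over $Z$ in any way.

\medskip\noindent\emph{The equations.}
Let $z_0\in B^4$ be the base point. Let $\mathcal B$ be the Banach manifold of connections on $Z\times G$, modulo gauge transformations equal to $1$ at $z_0$. The group $V$ acts on $\mathcal B$. Join $z_0$ to each cylinder by a fixed path, and continue that path along the line $[-1,\ell_i+1]\times\{0\}$ in the core. For a connection $A$, let $g_i(s)\in G$ be the holonomy around the circle $\{s\}\times\mathbb R/\Z$, based at $z_0$ by this path.

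Given $\Phi_{ij}\in\g$, parallel transport it from $z_0$ along the same path to the corner $(j-1,0)$ of $Q_{ij}$. Then transport it over $N_{ij}$, which we regard as cut open along the sides of the square, using a smooth family of paths fixed in the model. This gives a section $\widetilde\Phi_{ij}$ of the adjoint bundle over $N_{ij}$, of constant norm $|\Phi_{ij}|$. Let $\Xi$ be the bounded 2-form which equals $\widetilde\Phi_{ij}\psi$ on $N_{ij}$ and is zero elsewhere. Write $\Phi=(\Phi_{ij})$ and $|\Phi|^2=\sum|\Phi_{ij}|^2$. For $x\in B$, consider the equations
\begin{equation}\label{eq:main}
F_A^+=\Xi^+,\qquad g_i(j)=y_i(x)(j/\ell_i)\quad(1\le i\le n,\ 1\le j\le\ell_i-1)
\end{equation}
in the unknowns $([A],\Phi)$. They are $V$-equivariant.

Parallel transport depends smoothly on $A\in C^0$, and the inclusion $L^6_1\subset C^0$ is compact. So near its solutions, \eqref{eq:main} is the zero set of a smooth Fredholm section, with the first equation valued in $L^6$. Since $b_1(Z)=0$, the index for fixed $x$ is
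\[
-8b^+(Z)+8\sum\ell_i-8\sum(\ell_i-1)=-8k.
\]

\medskip\noindent\emph{The estimate.}
Let $\Lambda$ bound the speed of all the loops $y_i(x)$. We claim that there are $q$ and $\delta>0$, depending only on $L$, such that every solution with $|\Phi|\le\delta$ satisfies
\begin{equation}\label{eq:apriori}
|\Phi|\le2\Lambda\Bigl(\sum_i1/\ell_i\Bigr)^{1/2}.
\end{equation}
Below, $c$ denotes constants depending only on $L$, and $c'$ denotes constants depending only on $L$ and $q$. We choose $\delta$ last, small enough for every application of Lemma \ref{lem:uhl}.

The bundle is trivial, so $\int_Z\langle F_A\wedge F_A\rangle=0$. Therefore
\begin{equation}\label{eq:energy}
\|F_A\|_{L^2}^2=2\|\Xi^+\|^2_{L^2}\le c'|\Phi|^2.
\end{equation}
The form $\Theta=F_A-\Xi$ is anti-self-dual. Expanding $\int\langle\Theta\wedge\Theta\rangle=-\|\Theta\|^2_{L^2}$ gives
\begin{equation}\label{eq:identity}
\|\Theta\|_{L^2}^2+\sum q_{ij}|\Phi_{ij}|^2=2\sum\int_{N_{ij}}\langle F_A,\widetilde\Phi_{ij}\rangle\wedge\psi .
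\end{equation}

Let $U_{ij}$ be the part of the $i$th handle over $[j-2,j+1]\times\mathbb R/\Z$. Include $B^4$ in it if $j=1$, and include the part over the cap if $j=\ell_i$. Let $U^0_{ij}\subset U_{ij}$ be the complement of the parts over the twist discs. The geometry of $U^0_{ij}$ does not depend on $q$. Put
\[
\eps_{ij}=\|F_A\|_{L^2(U_{ij})}+\|F_A^+\|_{L^\infty(U_{ij})},
\]
and define $\eps^0_{ij}$ in the same way using $U^0_{ij}$. Each point lies in at most $n+3$ of these sets, and $\psi=\rho$ away from the twist discs. Hence
\begin{equation}\label{eq:sums}
\sum\eps_{ij}^2\le c'|\Phi|^2,\qquad \sum(\eps^0_{ij})^2\le c\bigl(\|\Theta\|_{L^2}^2+|\Phi|^2\bigr).
\end{equation}

The unit disc bundle in the cut-open cell $N_{ij}$ lies in the interior of a ball which is immersed, at most two-to-one, in $U_{ij}$. For fixed $q$ there are finitely many models for this ball. By Lemma \ref{lem:uhl} there is a gauge there with $|a|\le c'\eps_{ij}$. After a constant gauge transformation we also have $|\widetilde\Phi_{ij}-\Phi_{ij}|\le c'\eps_{ij}|\Phi_{ij}|$. Up to an error $c'\eps_{ij}^2|\Phi_{ij}|$, the $(i,j)$ integral in \eqref{eq:identity} is thus the inner product of $\Phi_{ij}$ with
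\[
\int_{N_{ij}}da\wedge\psi=\pm\int_{z\in\mathbb D}\Bigl(\oint_{\partial Q_{ij}\times\{z\}}a\Bigr)\rho .
\]
The same gauge gives
\[
\Bigl|\oint_{\partial Q_{ij}\times\{z\}}a\Bigr|\le\dist\bigl(\hol(\partial Q_{ij}\times\{z\}),1\bigr)+c'\eps_{ij}^2 .
\]

We bound this holonomy with constants that are independent of $q$. For $|z|\le1$, the annulus $\partial Q_{ij}\times[0,z]$ lies in $U_{ij}^0$. Cut it into a bounded number of small rectangles, and apply Lemma \ref{lem:uhl} on a Euclidean ball around each one. This shows that replacing $z$ by $0$ changes the distance above by at most $c\,\eps^0_{ij}$. For $z=0$ the distance is $\dist(g_i(j-1),g_i(j))$.

The circles at $s=0$ and $s=\ell_i$ bound fixed singular discs in $U^0_{i1}$ and $U^0_{i\ell_i}$. The same subdivision argument shows that $g_i(0)$ and $g_i(\ell_i)$ lie within $c\,\eps^0_{i1}$ and $c\,\eps^0_{i\ell_i}$ of $1$, respectively. Together with \eqref{eq:main}, this gives
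\[
\dist\bigl(g_i(j-1),g_i(j)\bigr)\le\Lambda/\ell_i+c\,\eps^0_{ij}\qquad(1\le j\le\ell_i).
\]

The right side of \eqref{eq:identity} is therefore at most $2\sum|\Phi_{ij}|\,(\Lambda/\ell_i+c\,\eps_{ij}^0+c'\eps_{ij}^2)$. By \eqref{eq:sums} and the Cauchy--Schwarz inequality,
\[
\|\Theta\|_{L^2}^2+q|\Phi|^2\le2\Lambda\Bigl(\sum_i1/\ell_i\Bigr)^{1/2}|\Phi|+c|\Phi|\bigl(\|\Theta\|_{L^2}+|\Phi|\bigr)+c'|\Phi|^3 .
\]
Choose $q\ge c^2/4+c+2$, and then choose $\delta$ with $c'\delta\le1$. Since $c|\Phi|\|\Theta\|_{L^2}\le\|\Theta\|_{L^2}^2+c^2|\Phi|^2/4$, we obtain \eqref{eq:apriori}.

\medskip\noindent\emph{Compactness and property (1).}
Take $p_0$ so large that the right side of \eqref{eq:apriori} is less than $\delta/2$. Consider the solutions $(x,[A],\Phi)$ with $|\Phi|<\delta$. By \eqref{eq:energy}, we may assume that their energy is below the universal threshold of Lemma \ref{lem:uhl}. Applying that lemma on small geodesic balls in $Z$ bounds their curvatures in $L^6$. By \cite{Uhl}, any sequence of solutions has a subsequence which, after based gauge transformations, converges weakly in $L^6_1$ and hence uniformly. The forms $\Xi$ then converge uniformly, and ellipticity makes the convergence strong. The limit has $|\Phi|\le\delta/2$. So this set of solutions is compact.

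The action of $V$ on $B$ is free, so we may pass to the quotient and make a small generic perturbation of the Fredholm section there. The perturbed zero set is $M/V$, for a closed free $V$-manifold $M$ of dimension $\dim B-8k$. Let $\pi$ be its projection to $B$. The map $M\to\mathcal B$ defines an equivariant family of $G$-bundles on $Z$, trivialized at $z_0$. Its classifying map is a $V$-map $M\to\Bun(Z)$.

The restriction of this family to $S_i$ is clutched by the holonomies of a family of based loops sweeping out $S_i$. These are the $g_i(s)$, completed over the two end discs. By the local gauges above, $g_i(s)$ is within $c'\delta$ of $g_i(j)$ for $s\in[j-1,j]$, and the holonomies over the end discs are within $c'\delta$ of $1$. For small $\delta$, large $p_0$ and a small perturbation, the clutching loop is therefore uniformly close to a fixed reparametrization of $y_i(x)$. Joining the two by shortest geodesics proves (1).

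\medskip\noindent\emph{Property (2).}
For constant loops we can take $\Lambda=0$ in \eqref{eq:apriori}. The solutions then have $\Phi=0$ and $A$ flat. They form the compact space $\mathcal R\subset\mathcal B$ of flat connections.

At the trivial connection $\theta$, the linearization is a scalar operator tensored with the identity of $\g$, and we claim that it is injective. If it had a kernel, the kernel would contain a nonzero element with values in a line of $\g$. Small multiples of such an element solve \eqref{eq:main} exactly, because everything commutes. So the element has $\Phi=0$ and $da=0$. Since $b_1(Z)=0$, it is tangent to the based gauge orbit, a contradiction. Hence $\theta$ is isolated in $\mathcal R$, and the cokernel at $\theta$ is $\g^k$.

The equations with constant loops can be posed over any free $V$-manifold. The Poincar\'e dual of the projection of their perturbed zero set is natural in that manifold, so it comes from a class in $H^{8k}(BV)$. The contribution of $\theta$ to this class is the Euler class $e^k$ of the cokernel. Let $u$ be the contribution of $\mathcal R\setminus\{\theta\}$.

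A $V$-fixed point of $\mathcal R$ has holonomy in $G^V=(\Z/2)^2$, and so equals $\theta$ because $H_1(Z;\F)=0$. Every point of the compact set $\mathcal R\setminus\{\theta\}$ thus has a proper stabilizer, which fixes a nonzero vector of $\g$. A partition of unity gives a $V$-map from a neighborhood of this set to $\g^r\setminus\{0\}$, for some $r$. So $e^r$ vanishes on the corresponding part of the perturbed zero set, and $e^ru=0$ by the projection formula. Since $H^*(BV)$ is a domain, $u=0$. This proves (2).
\end{proof}

\section{Proofs of main results}

\noindent\textbf{Proof of Theorem \ref{thm:main}:}
The plan is as follows. The top cell of the closed manifold $P\cup-X$ imposes a relation on bundles. This relation turns the moduli space of Proposition \ref{prop:moduli} into a class in $h^{8k}$, whose augmentation over the constant loops is $e^k$. If $X$ is small, then Lemma \ref{lem:ghost} can be applied $8k+1$ times, and each application raises the filtration of the class. This forces $e^k=0$.

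\medskip\noindent\emph{The choice of $p_0$.}
The pair $((\Omega G)^n\times EV,\ \{1\}\times EV)$ is $V$-homotopy equivalent to a pair of free $V$-complexes with finite skeleta. Take the $7n$-skeleton, thicken its quotient to a compact manifold, double, and pass to the $V$-cover. This gives a closed free $V$-manifold $B$ which contains the skeleton as an equivariant retract, and hence a $V$-map $y\colon B\to(\Omega G)^n$. After a homotopy, $y$ is smooth, and its loops are constant on an invariant neighborhood $B^0$ of the subcomplex coming from $\{1\}\times EV$. Cellular approximation gives the following property.
\begin{itemize}
\item[$(*)$] Let $(B',B_0)$ be a pair of free $V$-complexes of dimension at most $7n$. Every $V$-map $B'\to(\Omega G)^n$ which sends $B_0$ to the constant loops is $V$-homotopic to $y\circ\phi$, for a $V$-map $\phi\colon B'\to B$ with $\phi(B_0)\subset B^0$.
\end{itemize}
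Let $p_0$ be given by Proposition \ref{prop:moduli} for this family, and large enough that the trace $P$ is positive definite.

Let $X$ be as in the theorem. Put $b=b_2(X)$ and $k=b^-(X)$, and suppose for a contradiction that
\begin{equation}\label{eq:assume}
n>13^{8k+8}(b+1).
\end{equation}
The closed manifold $Z=P\cup-X$ has $H_1(Z;\F)=0$, $b^+(Z)=n+k$ and $b_2(Z)=N:=n+b$. Let $M$ be the manifold given by Proposition \ref{prop:moduli}.

\medskip\noindent\emph{The relation.}
Attach 2-cells to $Z$ to kill its fundamental group. Since $H_1(Z;\Z_{(2)})=0$, this adds a free summand to $H_2(Z;\Z_{(2)})$, which we kill with 3-cells. We obtain a simply connected complex $Z^+$ and a $\Z_{(2)}$-homology equivalence $Z\to Z^+$. As $V$ acts freely on $M$, the map $M\to\Bun(Z)$ lifts to $\Bun(Z^+)$ up to $V$-homotopy.

Since $H_3(Z,P;\F)\cong H^1(X;\F)=0$, the classes $S_i$ are independent mod 2. Extend them to elements $v_1=S_1,\dots,v_n=S_n,v_{n+1},\dots,v_N$ of $\pi_2(Z^+)$ which form a basis of $H_2(Z^+;\Z_{(2)})$. At the prime 2, the complex $Z^+$ is the wedge of these spheres with one 4-cell attached, and the attaching map is the cup product matrix. Multiplying by an odd integer, we get a symmetric integer matrix $(\omega_{ac})$, invertible mod 2, whose image in $\pi_3(Z^+)$ is zero.

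Let $\omega'$ be its upper left $n\times n$ block. With $v_c'=\sum_{a<c}\omega_{ac}v_a$, the relation in $\pi_3(Z^+)$ reads
\[
(S_1\vee\dots\vee S_n)\circ\omega'=-\sum_{c>n}\bigl(\omega_{cc}\,v_c\circ\eta+[v_c',v_c]\bigr).
\]
The right side factors through an element $\alpha\in\pi_3(\bigvee_{2b}S^2)$. Let $w\colon W\to K$ be the mapping path fibration of $\alpha^*\colon\Omega^{\times2b}\to K$. It is $V$-equivariant, and by Lemma \ref{lem:pairing} it is zero on homology in degrees greater than $36b$. Let
\[
\kappa\colon(\Omega G)^n\longrightarrow\Omega^{\times n}\xrightarrow{(\omega')^*}K .
\]
From now on, a space mapping to $(\Omega G)^n$ is given the pullback of $W$ under $\kappa$.

The relation and Proposition \ref{prop:moduli}(1) show that $\kappa\circ y\circ\pi$ lifts equivariantly to $W$. Thus $\pi$ lifts to the total space of the fibration over $B$. By (h2), the fundamental class of $M/V$ defines a class
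\[
\mu\in h^{8k}(B/V).
\]
By Proposition \ref{prop:moduli}(2), its augmentation restricts to $e^k$ on $B^0/V$.

\medskip\noindent\emph{Independent copies of $C$.}
The form $\omega'$ is the restriction of a form which is nondegenerate mod 2 to a subspace of codimension $b$. So it has rank at least $n-b$ mod 2. A symmetric form over $\Z_{(2)}$ which is nonzero mod 2 splits off a unimodular summand of rank one or two. Splitting repeatedly and clearing odd denominators, we find at least $(n-b)/2$ pairs of vectors $\lambda_i,\lambda_i'\in\Z^n$ such that $\omega'(\lambda_i,\lambda_i')$ is odd and vectors from different pairs are orthogonal. We allow $\lambda_i=\lambda_i'$.

The Gram matrix of each pair defines a map $\Omega\times\Omega\to K$. By Lemma \ref{lem:pairing}, its restriction to $C$ takes $[C]$ to $t$. By (b), there are at most $16$ based homotopy classes of maps $C\to K$. So we may keep $r$ of the pairs, with
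\begin{equation}\label{eq:r}
(n-b)/32\le r\le n,
\end{equation}
which all give the same homotopy class $\varphi\colon C\to K$. Define a $V$-map $\lambda\colon(\Omega G\times\Omega G)^r\to(\Omega G)^n$ by the pointwise products
\[
\lambda\bigl((\gamma_i,\gamma_i')_i\bigr)_a=\prod_i\gamma_i^{\lambda_{ia}}(\gamma_i')^{\lambda'_{ia}} .
\]
By orthogonality, $\kappa\circ\lambda$ is nonequivariantly homotopic to the product of the $r$ maps defined by the Gram matrices.

\medskip\noindent\emph{Raising the filtration.}
We construct finite free $V$-complexes $B_0\subset B_1\subset\dots\subset B_{8k+1}$, with compatible $V$-maps to $(\Omega G\times\Omega G)^r$. Let $B_0$ be the $8k$-skeleton of $EV$, mapped to the constant loops.

Suppose that $B_j$ has been constructed and has dimension $\delta_j$. Let $T_j$ be the integer which Lemma \ref{lem:ghost} provides for $B_j\to K$ and $\varphi$. Form
\[
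B_{j+1}=B_j\cup\bigl(V\times B_j\times C^{T_j}\bigr),
\]
where $(v,x,\mathrm{pt})$ is glued to $vx\in B_j$. On $\{1\}\times B_j\times C^{T_j}$, use the given map on $B_j$, and send the copies of $C$ to $T_j$ factors $\Omega G\times\Omega G$ on which $B_j$ is constant. Extend equivariantly. The inclusion $B_j\to B_{j+1}$ factors through $B_j\times C^{T_j}$, so Lemma \ref{lem:ghost} gives
\begin{equation}\label{eq:zero}
h^i(B_{j+1})\longrightarrow h^i(B_j)\quad\text{is zero for all }i\ge0 .
\end{equation}

We must check that we do not run out of factors. Put $d_j=\delta_j+12b+1$. Then $T_j\le2d_j$ and $d_{j+1}=d_j+6T_j\le13d_j$. Also $d_0\le20b+1$, since $k\le b$. Hence
\[
\sum_{j=0}^{8k}T_j\le13^{8k+1}(20b+1)\le r,
\]
by \eqref{eq:assume} and \eqref{eq:r}. Moreover $B_{8k+1}$ has dimension at most $8k+6r\le7n$.

By $(*)$, we can pull $\mu$ back to $B_{8k+1}/V$. Let $\mu_j\in h^{8k}(B_j/V)$ be its restrictions. The augmentation of $\mu_0$ is $e^k$. Suppose that $\mu_{j+1}$ has filtration at least $s$ in the sense of (h3), where $0\le s\le8k$. Its leading term lies in a subquotient of $H^s(V;h^{8k-s}(B_{j+1}))$. By \eqref{eq:zero} this term restricts to zero, so $\mu_j$ has filtration at least $s+1$.

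Starting from $s=0$, we conclude that $\mu_0$ has filtration at least $8k+1$. The same is then true of its augmentation in $H^{8k}(B_0/V)$. An ordinary cohomology class of degree $8k$ and filtration $8k+1$ is zero. But $H^{8k}(BV)\to H^{8k}(B_0/V)$ is injective, and $e^k\ne0$. This contradiction disproves \eqref{eq:assume}.

Finally, $k\le b$ and $b+1\le13^b$ give $n\le13^{9b+8}$. Since $9\ln13<24$, we get $b\ge\frac1{24}\ln n-1$.
\qed

\bigskip

\noindent\textbf{Proof of Corollary \ref{cor:seifert}:}
Choose $n$ with $\frac1{24}\ln n-1>b+2$, and let $p_0$ be the constant of Theorem \ref{thm:main} for the $n$-component unlink $U_n$. For any $a\ge\max(p_0,2)$, put $p_1=a+1$ and $p_{i+1}=ap_1\cdots p_i+1$. By induction,
\[
\frac1a-\sum_{i=1}^n\frac1{p_i}=\frac1{ap_1\cdots p_n}.
\]
So surgery on a 0-framed unknot together with $n+1$ meridians, framed $-a,p_1,\dots,p_n$, gives a Seifert fibered homology sphere $\Sigma=\Sigma(a,p_1,\dots,p_n)$. It differs from $S^3_{p_1,\dots,p_n}(U_n)$ by two integral surgeries.

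Suppose that $\Sigma$ bounds $X$ with $H_1(X;\F)=0$ and $b_2(X)\le b$. Attaching two 2-handles gives a filling of $S^3_{p_1,\dots,p_n}(U_n)$ with $H_1(\,\cdot\,;\F)=0$ and $b_2\le b+2$. This contradicts Theorem \ref{thm:main}. For the last statement, the union of a trace and an $\F$-homology cobordism would be such an $X$.
\qed

\bigskip

\noindent\textbf{Proof of Corollary \ref{cor:knots}:}
The continued fraction has odd numerator, so $J$ is a knot. After mirroring $J$ if necessary, its branched double cover is the surgery on a linear chain of $n$ unknots with framings $p_1,\dots,p_n$. Let $S\subset B^4$ be a smooth connected surface bounded by $J$. The double cover $X$ of $B^4$ branched along $S$ has $H_1(X;\F)=0$ and $b_2(X)=b_1(S)$; see \cite{GL}. Theorem \ref{thm:main} now gives $b_1(S)\ge\frac1{24}\ln n-1$.
\qed

\end{document}
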